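\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sE}{\mathsf E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Tensorization along Brownian bridges,\\ the identity $H=W$ and essential self-adjointness\\ on Riemannian path spaces}
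\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Sobolev calculus of Brownian paths on a compact Riemannian manifold by viewing the Wiener measure, conditioned on finitely many times, as a product of bridges. We prove that weak and strong Sobolev spaces coincide on path and loop spaces for every exponent $p\in(1,\infty)$, which solves the Markov uniqueness problem. We then show that the Ornstein--Uhlenbeck operator on path space is essentially self-adjoint on smooth cylindrical functions.
\end{abstract}

\section{Introduction}

This paper deals with two uniqueness questions in the Malliavin calculus over a compact Riemannian manifold $M$. Let $X=C([0,1];M)$ and let $\mm$ be the law of either the Brownian motion starting at $o$ (the \emph{free case}) or the Brownian bridge from $o$ to $o'$ (the \emph{pinned case}, which includes based loops). The basic object is the energy
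$$
\int_X|Df|^2\,d\mm,
$$
where $D$ is the gradient defined through stochastic parallel transport for the Levi-Civita connection \cite{Bi,Dr92}. It is first defined on the class $\Cyl$ of smooth functions of finitely many positions of the path. Its closure is the Dirichlet form of the diffusion built in \cite{DrRo}, and $L=-D^*D$ is the Ornstein--Uhlenbeck operator.

One would like to know that the theory is determined by what it prescribes on $\Cyl$. The first question is whether
\begin{equation}\label{eq:HW}
H^{1,p}(X,\mm)=W^{1,p}(X,\mm),
\end{equation}
where $H^{1,p}$ is the closure of $\Cyl$ and $W^{1,p}$ is defined through integration by parts. The second question is whether $(L,\Cyl)$ has only one self-adjoint extension in $L^2(X,\mm)$.

Both answers are positive on the flat Wiener space, see \cite{Su} for the first one. Essential self-adjointness is also known for paths and loops in compact Lie groups, when the gradient is defined by group translations \cite{Ac,Ai}. For a general $M$, Eberle's theory \cite{Eb} shows that \eqref{eq:HW} with $p=2$ amounts to \emph{Markov uniqueness}, namely uniqueness among the self-adjoint extensions that generate a sub-Markov semigroup. Elworthy and Li \cite{ElLi07} characterized the weak space through It\^o maps and reformulated the problem in those terms; it is presented as open there and in \cite{ElLi06}. To our knowledge neither question has been answered before, even for the round sphere $S^2$. There are two known obstacles. For $f\in\Cyl$ the function $|Df|^2$ is not cylindrical, because parallel transport depends on the whole path. Moreover, the Levi-Civita Ricci curvature of path space is given by a divergent trace \cite{CrMa}.

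A similar $H=W$ question arises in the treatment of product metric measure spaces by Ambrosio, Pinamonti and Speight. In \cite[Theorem~3.4]{APS} a function which is only known to be Sobolev in each factor is shown to be a limit of regular functions. Their scheme is to replace the energies by merely \emph{equivalent} quadratic forms adapted to the product, to estimate finite-dimensional approximations by orthogonality, and to conclude by lower semicontinuity, so that the loss of a constant does no harm. Our argument resembles this scheme, although no statement of \cite{APS} applies directly. Given its positions at the times $j/n$, the path consists of $n$ independent bridges. The part of the calculus that these positions do not determine is a sum of contributions of size $n^{-1/2}$, one for each bridge. By orthogonality the sum stays bounded, and boundedness is enough. We obtain three results, for every compact $M$.

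\smallskip\noindent
(a) The identity \eqref{eq:HW} holds for all $p\in(1,\infty)$, in the free and in the pinned case (Theorem~\ref{thm:HW}).

\smallskip\noindent
(b) In both cases $(L,\Cyl)$ is Markov unique (Corollary~\ref{cor:Markov}).

\smallskip\noindent
(c) In the free case $(L,\Cyl)$ is essentially self-adjoint (Theorem~\ref{thm:esa}). We do not prove this stronger property in the pinned case.

\smallskip
Section~\ref{sec:tens} describes the product structure and shows that the divergence splits accordingly. Finite-dimensional approximations of the geometry of $X$ were studied in \cite{AnDr,CrZh}. Section~\ref{sec:HW} contains the proofs of (a) and (b). The use of finite-dimensional conditional expectations for Markov uniqueness is familiar from the linear theory \cite{RoZh,Eb}.

Section~\ref{sec:esa} is devoted to (c). As in the method of Liskevich and Semenov \cite{LiSe}, we solve approximate resolvent equations and use a priori estimates, including an $L^4$ bound on gradients. We make no attempt to renormalize the curvature, so our bound on second derivatives diverges like $n^{1/2}$. Orthogonality of the bridges provides exactly the compensating factor $n^{-1/2}$.

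\section{Notation and preliminary results}

The manifold $M$ is smooth, compact, connected, without boundary and of dimension $d$. We embed it isometrically in $\R^N$ and denote by $\Pi_x$ the orthogonal projection onto $T_xM$. The Riemannian distance ${\sf d}(x,y)$ is comparable to $|x-y|$. Constants $C$ may depend on $M$, on integrability exponents and on fixed smooth functions, but never on the parameters $n$, $\eps$ below. We write $\E$ for integration with respect to $\mm$ and $\|\cdot\|_q$ for the norm of $L^q(\mm)$.

\subsection{Heat kernel and Brownian bridges}

The heat kernel $p_t$ of $\Delta/2$ satisfies, for $0<t\le1$ and $k=1,2$,
\begin{gather}
C^{-1}t^{-d/2}e^{-C|x-y|^2/t}\le p_t(x,y)\le Ct^{-d/2}e^{-|x-y|^2/(Ct)},\label{eq:gauss}\\
|\nabla_x^k\log p_t(x,y)|\le C\Bigl(\frac{|x-y|}t+\frac1{\sqrt t}\Bigr)^k,\label{eq:logder}
\end{gather}
see \cite[Chapter~5]{Hsu} and \cite{StTu}.

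A frame is a linear isometry $u:\R^d\to T_xM$. We set $R_u(a,a')=u^{-1}R(ua,ua')u$ and $\Ric_u\,a=\sum_\alpha R_u(a,e_\alpha)e_\alpha$, where $R$ is the curvature tensor and $(e_\alpha)$ is the canonical basis of $\R^d$. Given an initial frame, a continuous semimartingale $\gamma$ in $M$ has a horizontal lift $U$ and an anti-development $b$, with $b_0=0$ and
\begin{equation}\label{eq:dev}
d\gamma=U\circ db,\qquad d(Ue_\alpha)={\rm II}(U\circ db,Ue_\alpha).
\end{equation}
Here ${\rm II}$ is the second fundamental form and $\circ$ denotes Stratonovich integration. Inside integrals, $\Ric$ stands for $\Ric_{U_t}$. We use the pathwise versions \cite{Ka} of $U$, $b$ and of all stochastic integrals. They are valid under every semimartingale law, hence compatible with conditioning on endpoints.

We write $Y=O(c)$ if the $L^q$ norm of the random variable $Y$ is at most $C_q\,c$ for every $q<\infty$. The next lemma is proved in the appendix.

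\begin{lemma}[Short bridges]\label{lem:bridge}
Let $\gamma$ be the Brownian bridge from $x$ to $y$ in time $\eps\in(0,1]$. Set $\lambda=(1+|x-y|^2/\eps)^{1/2}$ and $\tau=U_\eps U_0^{-1}:T_xM\to T_yM$. The following estimates hold uniformly in $x,y,\eps$.
\begin{itemize}
\item[(i)] $db=dw+a_t\,dt$, with $w$ a Brownian motion and $a_t=O(\lambda/\sqrt{\eps-t})$.
\item[(ii)] Let $\Phi$ be a smooth matrix-valued function of the frame and let $\eta\in C^1([0,\eps])$, $|\eta|\le1$. The It\^o and Stratonovich integrals of $\eta\,\Phi(U)$ against $b$ are $O(\sqrt\eps\lambda)$, and
$$\int_0^\eps\Phi(U)\circ db=\Phi(U_0)b_\eps+O(\eps\lambda^2).$$
\item[(iii)] $U_\eps-U_0=O(\sqrt\eps\lambda)$, \ $U_0b_\eps=y-x+O(\eps\lambda^2)$, \ and \ $\tau=\Pi_y|_{T_xM}+O(\eps\lambda^2)$.
\end{itemize}
\end{lemma}

\subsection{Gradient and integration by parts}

Fix a frame $U_0$ at $o$. Let $\HH$ be the space of $h\in H^1([0,1];\R^d)$ with $h(0)=0$, and also $h(1)=0$ in the pinned case, normed by $|h|^2=\int_0^1|\dot h|^2dt$. Its reproducing kernel is $K(t,s)=t\wedge s$ in the free case and $K(t,s)=t\wedge s-ts$ in the pinned case.

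We denote by $\Cyl$ the algebra of smooth functions of $(\gamma_{s_1},\dots,\gamma_{s_k})$, and by $\mathcal S\supset\Cyl$ the algebra of smooth functions of $(U_{s_1},\dots,U_{s_k})$. Here $k$ is arbitrary and $s_i\in(0,1]$, with $s_i<1$ in the pinned case. For $h\in\HH$ and $F\in\mathcal S$, let $D_hF$ be the derivative of $F$ along the variation in which $\gamma_s$ has velocity $U_sh(s)$ and $U_s$ has covariant derivative $U_sq^h_s$, where
\begin{equation}\label{eq:q}
q^h_s=\int_0^sR_{U_t}(\circ\,db_t,h(t)).
\end{equation}
An integration by parts in $t$ shows that $D_hF=\la DF,h\ra$, with $DF\in L^q(\mm;\HH)$ for all $q<\infty$. For $g\in\Cyl$ one finds the usual gradient
\begin{equation}\label{eq:grad}
Dg=\sum_iK(\cdot,s_i)\,U_{s_i}^{-1}\nabla_ig.
\end{equation}

The following formula is classical, see \cite{Bi,Dr92,EnSt} and, for bridges, \cite{Dr94}. We recall the argument because we need it on $\mathcal S$ and not only on $\Cyl$.

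\begin{proposition}\label{prop:ibp}
For all $F\in\mathcal S$ and all Lipschitz $h\in\HH$ one has
$$
\E[D_hF]=\E[F\,D^*h],\qquad\text{where}\quad D^*h:=\int_0^1\la\dot h+\tfrac12\Ric\,h,db\ra .
$$
\end{proposition}
\begin{proof}
In the free case let $\xi=\dot h+\frac12\Ric\,h$ and $b^\sigma=\int e^{-\sigma q^h}db+\sigma\int\xi\,dt$. By the theorems of L\'evy and Girsanov, $b^\sigma$ is a Brownian motion after a change of measure whose density has derivative $-D^*h$ at $\sigma=0$. The development $U^\sigma$ of $b^\sigma$ is differentiable in $\sigma$ in every $L^q$. By the structure equations, the horizontal and vertical components $(\theta,\omega)$ of its derivative at $\sigma=0$ solve
$$
d\theta=d(\partial_\sigma b^\sigma)+\omega\circ db,\qquad d\omega=R_U(\circ\,db,\theta).
$$
Since $\partial_\sigma b^\sigma=h-\int q^h\circ db$ at $\sigma=0$, the solution is $(h,q^h)$. The formula follows by differentiating the expectation of $F(U^\sigma)$ under the new measure, which is constant in $\sigma$.

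In the pinned case, suppose first that $h$ vanishes on $[s,1]$, where $s<1$ exceeds all the times in $F$. Then it suffices to apply the free formula to $F\,p_{1-s}(\gamma_s,o')$. A general $h$ is the limit of the uniformly Lipschitz functions $h_k(t)=h(t)\min\{1,(k(1-t)-1)^+\}$. We have $D_{h_k}F=D_hF$ for large $k$, and $D^*h_k\to D^*h$ in every $L^q$ by Lemma~\ref{lem:bridge}(i) with $\eps=1$.
\end{proof}

\subsection{Strong and weak Sobolev spaces}

Let $\mathcal V$ be the linear span of the fields $Fh$, with $F\in\mathcal S$ and $h\in\HH$ piecewise affine, and set
\begin{equation}\label{eq:div}
D^*(Fh)=F\,D^*h-D_hF.
\end{equation}
Proposition~\ref{prop:ibp} gives $\E[F\,D^*u]=\E\la DF,u\ra$ for $F\in\mathcal S$ and $u\in\mathcal V$. Hence $D^*:\mathcal V\to\bigcap_{q<\infty}L^q$ is well defined and $D$ is closable in $L^p$. By \eqref{eq:grad}, $D$ maps $\Cyl$ into $\mathcal V$. Therefore $L=-D^*D$ is a symmetric nonpositive operator on $\Cyl$, and
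\begin{equation}\label{eq:leib}
D^*(F\,Dk)=-F\,Lk-\la DF,Dk\ra\qquad F\in\mathcal S,\ k\in\Cyl.
\end{equation}

\begin{definition}
Let $1<p<\infty$. The space $H^{1,p}(X,\mm)$ is the domain of the closure of $(D,\Cyl)$ in $L^p$. The space $W^{1,p}(X,\mm)$ consists of the $f\in L^p(\mm)$ for which there is $\Xi\in L^p(\mm;\HH)$ such that
\begin{equation}\label{eq:weak}
\E[f\,D^*u]=\E\la\Xi,u\ra
\end{equation}
for all $u=g\,Dk$ with $g,k\in\Cyl$.
\end{definition}

This is the class of test fields used in \cite{Eb}. A larger class can only give a smaller weak space.

\section{Tensorization of the Wiener measure}\label{sec:tens}

Let $n\ge2$ be a power of $2$. We set $\eps=1/n$, $t_j=j\eps$, $J_j=[t_{j-1},t_j]$, and from now on $U_j$ means $U_{t_j}$. Let $n'=n$ in the free case and $n'=n-1$ in the pinned case, and define
$$
\pi:X\to M^{n'},\qquad\pi(\gamma)=(\gamma_{t_1},\dots,\gamma_{t_{n'}}).
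$$
For $x\in M^{n'}$ and $V\in T_xM^{n'}$ we put $x_0=o$, $V_0=0$, and in the pinned case $x_n=o'$, $V_n=0$. The law $\mm_n$ of $\pi$ has a smooth positive density $\rho$, proportional to $\prod_{j=1}^np_\eps(x_{j-1},x_j)$.

Under the conditional law $\mm_x$ given $\pi=x$, the pieces $\gamma|_{J_j}$ are independent Brownian bridges. We write $\E_x$, $\Var_x$, $\|\cdot\|_{q,x}$ for expectations, variances and norms under $\mm_x$, and the notation $O(\cdot)$ will also refer to $\mm_x$. A random variable is \emph{$j$-local} if, given $x$, it is a function of $\gamma|_{J_j}$. An expression built from $U$ and $db$ on $J_j$ is $j$-local as soon as it is unchanged by a rotation of the frame $U_{j-1}$. An example is $\tau_j=U_jU_{j-1}^{-1}$. If $Y_j$ is $j$-local and centered, the Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{eq:MZ}
\Bigl\|\sum_jY_j\Bigr\|^2_{q,x}\le C\sum_j\|Y_j\|^2_{q,x}\qquad 2\le q<\infty.
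\end{equation}

We need a deterministic substitute for $\tau_j$. Let $T(x,y):T_xM\to T_yM$ be a family of linear contractions, smooth in $(x,y)\in M^2$ and possibly depending on $\eps$, such that
\begin{equation}\label{eq:T}
\bigl|T(x,y)-\Pi_y|_{T_xM}\bigr|\le C(\eps+|x-y|^2).
\end{equation}
Until Section~\ref{sec:esa} one can take $T=\Pi_y$. We define
$$
T_j=T(x_{j-1},x_j),\qquad r_j=\tau_j-T_j,\qquad
\lambda_j=\Bigl(1+\frac{|x_j-x_{j-1}|^2}\eps\Bigr)^{1/2},\qquad\Lambda=\eps\sum_{j=1}^n\lambda_j^8\ \ge1.
$$
Lemma~\ref{lem:bridge}(iii) gives
\begin{equation}\label{eq:r}
r_j=O(\eps\lambda_j^2).
\end{equation}
On $T_xM^{n'}$ we use the norms
$$
|V|_x^2=\frac1\eps\sum_{j=1}^n|V_j-T_jV_{j-1}|^2,\qquad|V|_\infty=\max_j|V_j|.
$$
Since the $T_j$ are contractions, $|V|_\infty\le|V|_x$. The norm dual to $|\cdot|_x$ is denoted by the same symbol.

\begin{lemma}\label{lem:weights}
One has $|d\lambda_j|_x\le C\lambda_j$ and $|d\Lambda|_x\le C\Lambda$. All moments of $\lambda_j$ and $\Lambda$ under $\mm_n$ are bounded uniformly in $j$ and $n$, and there is a constant $\Lambda_0$ such that $\mm_n(\Lambda>\Lambda_0)\le C\eps$.
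\end{lemma}
\begin{proof}
By \eqref{eq:T} we have $|T_jv-v|\le C\sqrt\eps\lambda_j|v|$, so $|V_j-V_{j-1}|\le C\sqrt\eps\lambda_j|V|_x$ in $\R^N$. Hence
$$
|d\lambda_j^2(V)|=\tfrac2\eps|\la x_j-x_{j-1},V_j-V_{j-1}\ra|\le C\lambda_j^2|V|_x,
$$
which proves the first two bounds.

In the free case, \eqref{eq:gauss} bounds every moment of $\lambda_j$ conditionally on the past up to time $t_{j-1}$. So $\Lambda$ has bounded moments by Jensen's inequality. Moreover $\eps\sum_{j\le k}\lambda_j^8$ is at most a constant plus a martingale with second moment at most $C\eps$, and Chebyshev's inequality concludes. In the pinned case we treat the two halves of the path separately. The first half, and the reversed second half, have bounded density with respect to Brownian motions starting at $o$ and at $o'$.
\end{proof}

Let $\eta_i$ be the continuous function which is affine on every $J_j$ and satisfies $\eta_i(t_j)=\delta_{ij}$. We lift $V\in T_xM^{n'}$ to
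$$
\tilde V=\sum_{i=1}^{n'}\eta_i\,U_i^{-1}V_i\in\HH,
$$
so that $D_{\tilde V}(\psi\circ\pi)=d\psi(V)$ for smooth $\psi$. The random norm $|\tilde V|$ turns out to be equivalent to $|V|_x$.

\begin{lemma}\label{lem:norms}
For every $q<\infty$ one has $\|\tilde V\|_{q,x}\le C\sqrt\Lambda\,|V|_x$. If $\psi\in W^{1,p}(M^{n'})$, then $\psi\circ\pi\in H^{1,p}(X,\mm)$ and
\begin{equation}\label{eq:pull}
\|D(\psi\circ\pi)\|_p^p\le C\int\Lambda^{p/2}|d\psi|_x^p\,d\mm_n.
\end{equation}
\end{lemma}
\begin{proof}
Set $\omega^2=\eps^{-1}\sum_j|r_j|^2$, so that $\omega=O(\sqrt\Lambda)$ by \eqref{eq:r}. Since $|\tilde V|^2=\eps^{-1}\sum_j|V_j-\tau_jV_{j-1}|^2$, the norms $|\tilde V|$ and $|V|_x$ differ by at most $\omega|V|_\infty$, and both dominate $|V|_\infty$. Therefore
$$
(1+\omega)^{-1}|V|_x\le|\tilde V|\le(1+\omega)|V|_x,
$$
and the first claim follows. For smooth $\psi$ the gradient $D(\psi\circ\pi)$ is affine on each $J_j$, hence it is itself a lift. Consequently $|D(\psi\circ\pi)|\le(1+\omega)|d\psi|_x$, which gives \eqref{eq:pull}. The general case follows by approximation on the compact manifold $M^{n'}$, with $n$ fixed.
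\end{proof}

\begin{proposition}[Tensorization of the divergence]\label{prop:div}
There is a random linear form $B$ on $T_xM^{n'}$ such that
\begin{equation}\label{eq:divlift}
D^*\tilde Z=-(\Div Z)\circ\pi+B(Z\circ\pi)
\end{equation}
for every smooth vector field $Z$ on $M^{n'}$, where $\Div$ refers to the product metric. For every $q<\infty$ it satisfies
\begin{equation}\label{eq:Bvar}
\|B(V)-\E_xB(V)\|_{q,x}\le C\sqrt\Lambda\,|V|_x.
\end{equation}
\end{proposition}
\begin{proof}
We apply \eqref{eq:div} with $F=\la Z_i\circ\pi,U_ie_\alpha\ra$ and $h=\eta_ie_\alpha$. This variation moves only the $i$-th coordinate of $\pi$, and \eqref{eq:q} gives
$$\sum_\alpha q_{t_i}^{\eta_ie_\alpha}e_\alpha=\int_{J_i}\eta_i\Ric\circ db.$$
Summing over $i$ and $\alpha$ we obtain \eqref{eq:divlift} with $B=\sum_{j=1}^nB_j$, where
\begin{align*}
B_j(V)={}&\frac1\eps\bigl\la V_j-\tau_jV_{j-1},\,U_j(b_{t_j}-b_{t_{j-1}})\bigr\ra
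+\frac12\Bigl\la V_{j-1},U_{j-1}\int_{J_j}\eta_{j-1}\Ric\,db\Bigr\ra\\
&+\Bigl\la V_j,U_j\Bigl(\frac12\int_{J_j}\eta_j\Ric\,db-\int_{J_j}\eta_j\Ric\circ db\Bigr)\Bigr\ra .
\end{align*}
Each $B_j(V)$ is $j$-local. By Lemma~\ref{lem:bridge}, the last two terms are $O(\sqrt\eps\lambda_j|V|_\infty)$, while $U_j(b_{t_j}-b_{t_{j-1}})$ is $O(\sqrt\eps\lambda_j)$ and equals $x_j-x_{j-1}+O(\eps\lambda_j^2)$. Together with \eqref{eq:r} this gives
$$
B_j(V)=\frac1\eps\la V_j-T_jV_{j-1},x_j-x_{j-1}\ra+O\bigl(\lambda_j^2|V_j-T_jV_{j-1}|+\sqrt\eps\lambda_j^3|V|_\infty\bigr).
$$
The first term is constant under $\mm_x$. Hence, by \eqref{eq:MZ} and $\lambda_j^4\le\Lambda/\eps$,
\[
\|B(V)-\E_xB(V)\|_{q,x}^2\le C\sum_j\bigl(\lambda_j^4|V_j-T_jV_{j-1}|^2+\eps\lambda_j^6|V|_\infty^2\bigr)\le C\Lambda|V|_x^2.\qedhere
\]
\end{proof}

\section{The Sobolev space $W^{1,p}(X,\mm)$ and Markov uniqueness}\label{sec:HW}

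This section covers the free and the pinned case at once.

\begin{theorem}[$H=W$]\label{thm:HW}
Let $1<p<\infty$, $f\in L^p(\mm)$ and $\Xi\in L^p(\mm;\HH)$. The following are equivalent:
\begin{itemize}
\item[(i)] $f\in H^{1,p}(X,\mm)$ and $Df=\Xi$;
\item[(ii)] \eqref{eq:weak} holds for all $u\in\mathcal V$;
\item[(iii)] \eqref{eq:weak} holds for all $u=gh$, with $g\in\Cyl$ and $h\in\HH$ piecewise affine;
\item[(iv)] \eqref{eq:weak} holds for all $u=g\,Dk$, with $g,k\in\Cyl$.
\end{itemize}
In particular $H^{1,p}(X,\mm)=W^{1,p}(X,\mm)$.
\end{theorem}
\begin{proof}
It is clear that (i) implies (ii), and that (ii) implies (iii) and (iv). Let $p'$ be the conjugate exponent.

\smallskip\noindent
(ii)$\Rightarrow$(i). Set $\varphi(x)=\E_xf$. We test \eqref{eq:weak} with the lifts $\tilde Z\in\mathcal V$. By \eqref{eq:divlift}, the distributional differential of $\varphi\rho$ on $M^{n'}$ is
$$
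d(\varphi\rho)(V)=\rho\,\bigl(\E_x\la\Xi,\tilde V\ra-\E_x[f\,B(V)]\bigr).
$$
The same computation with $f=1$ gives $d\rho(V)=-\rho\,\E_xB(V)$. Since $\rho$ is smooth and positive,
$$
d\varphi(V)=\E_x\la\Xi,\tilde V\ra-\E_x\bigl[f\,\bigl(B(V)-\E_xB(V)\bigr)\bigr].
$$
H\"older's inequality, Lemma~\ref{lem:norms} and \eqref{eq:Bvar} show that $\varphi\in W^{1,p}(M^{n'})$, with
\begin{equation}\label{eq:dphi}
|d\varphi|_x^p\le C\Lambda^{p/2}\,\E_x\bigl[|f|^p+|\Xi|^p\bigr].
\end{equation}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\Lambda_0]$ and to $0$ on $[2\Lambda_0,\infty)$, and put $f_n=(\chi(\Lambda)\varphi)\circ\pi$. By Lemma~\ref{lem:weights}, $|d(\chi\circ\Lambda)|_x\le C$. Therefore \eqref{eq:pull} and \eqref{eq:dphi} give $f_n\in H^{1,p}(X,\mm)$ and
$$
\|Df_n\|_p\le C(\|f\|_p+\|\Xi\|_p).
$$
Moreover $f_n\to f$ in $L^p$, by martingale convergence and $\mm_n(\Lambda>\Lambda_0)\to0$. The graph of the closure of $D$ is weakly closed in a reflexive space, so $f\in H^{1,p}(X,\mm)$. Finally $Df=\Xi$, because both satisfy (ii) and $\mathcal V$ is dense in $L^{p'}(\mm;\HH)$.

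\smallskip\noindent
(iii)$\Rightarrow$(ii) and (iv)$\Rightarrow$(ii). For $F\in\mathcal S$ the pair $(F,DF)$ satisfies (ii) with every exponent. Fix $q>p'$. By the implication just proved, there are $g_i\in\Cyl$ with $g_i\to F$ and $Dg_i\to DF$ in $L^q$. By \eqref{eq:div} and \eqref{eq:leib} we can pass to the limit, so (iii) and (iv) remain valid with $F$ in place of $g$. For (iii) this is the claim.

For (iv), let $k_a$ be the $a$-th coordinate of $\gamma_s\in\R^N$. By \eqref{eq:grad},
$$
F\,K(\cdot,s)e_\alpha=\sum_{a=1}^NF\,(U_se_\alpha)_a\,Dk_a .
$$
The functions $K(\cdot,s)e_\alpha$ span the piecewise affine elements of $\HH$, and (ii) follows.
\end{proof}

The passage from $H=W$ to Markov uniqueness is Eberle's \cite{Eb}. We include a short proof.

\begin{corollary}[Markov uniqueness]\label{cor:Markov}
The Friedrichs extension is the only self-adjoint extension of $(L,\Cyl)$ in $L^2(X,\mm)$ which generates a sub-Markov semigroup.
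\end{corollary}
\begin{proof}
The Friedrichs extension is Markovian by the chain rule. Let $P_t$ and $\mathcal E$ be the semigroup and the quadratic form of any Markovian extension. Then $\mathcal E$ extends the energy on $H^{1,2}(X,\mm)$, so by Theorem~\ref{thm:HW} it suffices to show that its domain is contained in $W^{1,2}(X,\mm)$.

Since $L1=0$, there is a symmetric probability $\nu_t$ on $X^2$ with $\int f(\gamma)g(\gamma')\,d\nu_t=\E[fP_tg]$. Writing $[f]=f(\gamma')-f(\gamma)$, we have $\mathcal E(f)=\lim_{t\downarrow0}\frac1{2t}\int[f]^2d\nu_t$. Set $L_t=(P_t-\Id)/t$. For $f\in L^2$ and $g,k\in\Cyl$,
$$
\frac1{2t}\int g(\gamma)[f][k]\,d\nu_t=\frac12\E\bigl[f\bigl(kL_tg-L_t(gk)-gL_tk\bigr)\bigr]\ \longrightarrow\ \E[f\,D^*(g\,Dk)]
$$
as $t\downarrow0$. For $u=\sum_ig_iDk_i$, the same formula gives $\frac1{2t}\int(\sum_ig_i(\gamma)[k_i])^2d\nu_t\to\|u\|_2^2$. The Cauchy--Schwarz inequality then yields $|\E[f\,D^*u]|\le\mathcal E(f)^{1/2}\|u\|_2$, and the Riesz theorem provides $\Xi$.
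\end{proof}

\section{Essential self-adjointness}\label{sec:esa}

\begin{theorem}\label{thm:esa}
In the free case, $(L,\Cyl)$ is essentially self-adjoint in $L^2(X,\mm)$.
\end{theorem}

The proof occupies the whole section. We construct an elliptic operator $Q$ on $M^n$, estimate its resolvent (Proposition~\ref{prop:res}) and compare it with $L$ (Proposition~\ref{prop:comp}).

\subsection{The mean parallel transport}

Let $\bar\tau(x,y)$ be the mean of $\tau$ under the bridge from $x$ to $y$ in time $\eps$. By the Feynman--Kac formula, $p_\eps\bar\tau^*$ is the heat kernel of the connection Laplacian on $TM$, and we use this smooth version of $\bar\tau$.

Fix $\delta>0$ with $2\delta$ smaller than the injectivity radius. On $\{{\sf d}\le2\delta\}$ let $\tau^0(x,y)$ be the parallel transport along the minimal geodesic. We need the leading term of the heat kernel expansion, in the following form \cite[Theorem~1.1]{Lu}. On $\{{\sf d}\le2\delta\}$, the quotients of $p_\eps$ and $p_\eps\bar\tau$ by $(2\pi\eps)^{-d/2}e^{-{\sf d}^2/(2\eps)}$ differ by at most $C\eps$ in $C^2$ norm from $\Phi_0$ and $\Phi_0\tau^0$ respectively, where $\Phi_0$ is a smooth positive function. Consequently, on this set,
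\begin{equation}\label{eq:exp}
\Bigl\|\log p_\eps+\frac{{\sf d}^2}{2\eps}+\frac d2\log(2\pi\eps)\Bigr\|_{C^2}\le C,\qquad\|\bar\tau-\tau^0\|_{C^1}\le C\eps.
\end{equation}

From now on $T=\vartheta\bar\tau$, where $\vartheta:M^2\to[0,1]$ is smooth, equal to $1$ on $\{{\sf d}\le\delta\}$ and supported in $\{{\sf d}<2\delta\}$. This is a family of contractions, and it satisfies \eqref{eq:T} by Lemma~\ref{lem:bridge}(iii). The point of this choice is that
\begin{equation}\label{eq:good}
\E_xr_j=0\qquad\text{on}\quad\mathcal O:=\{x\in M^n:\ {\sf d}(x_{i-1},x_i)<\delta\text{ for all }i\}.
\end{equation}
Outside $\mathcal O$ some $\lambda_i^2$ is comparable to $1/\eps$, so
\begin{equation}\label{eq:bad}
\eps^{-3}\le C\Lambda\qquad\text{on }M^n\setminus\mathcal O.
\end{equation}

\begin{lemma}\label{lem:kernel}
For $\xi=(v,v')\in T_{(x,y)}M^2$ set $[\xi]=\eps^{-1/2}|v'-Tv|+|v|$. With $\lambda$ as in Lemma~\ref{lem:bridge}, one has on all of $M^2$
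$$
|\nabla T|\le C\sqrt\eps\lambda,\qquad|d\log p_\eps(\xi)|\le C\lambda^2[\xi],\qquad|\nabla^2\log p_\eps(\xi,\xi')|\le C\lambda^4[\xi][\xi'].
$$
\end{lemma}
\begin{proof}
Notice that $|\xi|\le2[\xi]$. On $\{{\sf d}\le\delta\}$ we use \eqref{eq:exp}. The first bound follows because $\nabla\tau^0$ vanishes on the diagonal. The other two follow from the first and second variation formulas, which give
$$
\bigl|d\tfrac{{\sf d}^2}2(\xi)\bigr|\le{\sf d}\,|v'-\tau^0v|,\qquad
\bigl|\nabla^2\tfrac{{\sf d}^2}2(\xi,\xi)-|v'-\tau^0v|^2\bigr|\le C{\sf d}^2|\xi|^2.
$$
On $\{{\sf d}>\delta\}$ we have $1/\eps\le C\lambda^2$ and $|\nabla T|\le C$. So it suffices to bound the derivatives of order $k\le2$ of $\log p_\eps$ by $C\eps^{-k}$. For derivatives in one variable this is \eqref{eq:logder}. For the mixed derivative we differentiate $p_\eps(x,y)=\int p_{\eps/2}(x,z)p_{\eps/2}(z,y)\,dz$ and use \eqref{eq:logder} with $k=1$.
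\end{proof}

\subsection{A finite-dimensional resolvent}

On $M^n$, the symbols $\nabla$, $\la\cdot,\cdot\ra$ and $|\cdot|$ refer to the product metric, and $\Div_\rho V=\Div V+d\log\rho(V)$. Endomorphisms of $T_xM^n=\bigoplus_jT_{x_j}M$ are written in blocks, with $j$ the row and $k$ the column, and are measured in the Hilbert--Schmidt norm. Let $A$ be the automorphism of $TM^n$ defined by
$$
(Ay)_j=T_j(Ay)_{j-1}+\sqrt\eps\,y_j,\qquad(Ay)_0=0.
$$
Thus $|Ay|_x=|y|$ and $|Ay|_\infty\le\sqrt\eps\sum_j|y_j|$. To a smooth function $\psi$ we associate
$$
z=z_\psi=A^*\nabla\psi,\qquad\sH=A^*(\nabla^2\psi)A,\qquad
|\sH|_\lambda^2=\sum_{j,k}\lambda_j^4|\sH_{jk}|^2,\qquad Q\psi=\Div_\rho(Az).
$$
Then $|z|=|d\psi|_x$ and $\sH$ is symmetric. The operator $Q$ is elliptic with smooth coefficients, and $\int\varphi\,Q\psi\,d\mm_n=-\int\la z_\varphi,z_\psi\ra\,d\mm_n$.

We record how $A$ interacts with derivatives. If $W=Ay$ is a vector field, differentiating the recursion gives
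\begin{equation}\label{eq:Gamma}
A^{-1}\nabla_{Av}W=\nabla_{Av}y+\Gamma_Wv,\qquad(\Gamma_Wv)_j:=\eps^{-1/2}(\nabla_{Av}T_j)W_{j-1}.
\end{equation}
When $v$ lies in a single block we have $|Av|_\infty\le\sqrt\eps|v|$. Hence Lemma~\ref{lem:kernel} yields
\begin{equation}\label{eq:Gammabound}
|(\Gamma_W)_{jk}|\le C\sqrt\eps\,\lambda_j|W|_\infty .
\end{equation}
Let $\sZ v=\nabla_{Av}z$. Differentiating $\la z,y\ra=d\psi(Ay)$ we find $\la\sZ v,y\ra=\la\sH v,y\ra+\la z,\Gamma_{Ay}v\ra$. Therefore
\begin{equation}\label{eq:ZH}
|\sZ_{jk}-\sH_{jk}|\le C\eps\sum_i\lambda_i|z_i|\le C\sqrt{\eps\Lambda}\,|z|.
\end{equation}

We call $\varphi\in\Cyl$ \emph{dyadic} if it involves only dyadic times. For large $n$ such a $\varphi$ is a function on $M^n$, and $|z_\varphi|\le C$ because $|V|_\infty\le|V|_x$.

\begin{proposition}\label{prop:res}
Let $\varphi$ be dyadic and let $\psi\in C^\infty(M^n)$ solve $\psi-Q\psi=\varphi$. For every $\kappa\ge0$ there is $C=C(M,\varphi,\kappa)$ such that
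$$
\int\Lambda^\kappa\bigl(|z|^2+\eps|\sH|_\lambda^2\bigr)\,d\mm_n\le C,\qquad\eps\int|z|^4\,d\mm_n\le C.
$$
\end{proposition}
\begin{proof}
All integrals are with respect to $\mm_n$. By the maximum principle, $|\psi|+|Q\psi|\le3\sup|\varphi|$.

\smallskip\noindent
{\bf Step 1.} {\it First derivatives.} We multiply the equation by $\Lambda^\kappa\psi$. Since $|d\Lambda|_x\le C\Lambda$, we get $\int\Lambda^\kappa|z|^2\le C\int\Lambda^\kappa(1+|z|)$. By Lemma~\ref{lem:weights}, $\int\Lambda^\kappa|z|^2\le C$ for every $\kappa$.

\smallskip\noindent
{\bf Step 2.} {\it Second derivatives.} We use the integrated Bochner identity on $(M^n,\mm_n)$,
\begin{equation}\label{eq:Bochner}
\int\Div_\rho V\,\Div_\rho W=\int\tr(\nabla V\circ\nabla W)+(\Ric_{M^n}-\nabla^2\log\rho)(V,W).
\end{equation}
Let $w$ be the multiplication of the $j$-th block by $w_j=\Lambda^\kappa\lambda_j^4\ge1$, and take $V=Az$, $W=A(wz)$. Then
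$$
|dw_j|_x\le Cw_j,\qquad\eps\sum_jw_j^2=\Lambda^{2\kappa+1},\qquad|V|_\infty\le|z|,\qquad|W|_\infty\le\Lambda^{\kappa+1/2}|z|.
$$
Since $\Div_\rho V=\psi-\varphi$, the left hand side of \eqref{eq:Bochner} equals
$$\int\la z_\varphi-z,wz\ra\le\frac C\eps\int\Lambda^{\kappa+1}|z|\le\frac C\eps.$$
By Lemma~\ref{lem:kernel},
$$
|(\Ric_{M^n}-\nabla^2\log\rho)(V,W)|\le C\sum_j\lambda_j^4(|z_j|+|V|_\infty)(w_j|z_j|+|W|_\infty)\le\frac C\eps\Lambda^{\kappa+2}|z|^2.
$$
By \eqref{eq:Gamma} we have $A^{-1}(\nabla V)A=\sH+\sE$ and $A^{-1}(\nabla W)A=w\sH+\sE'$, where
$$
\sE=\sZ-\sH+\Gamma_V,\qquad\sE'v=w(\sZ-\sH)v+\bigl(dw_j(Av)z_j\bigr)_j+\Gamma_Wv.
$$
The middle term of $\sE'$ has squared norm $\sum_j|dw_j|_x^2|z_j|^2$. For the other terms we sum the squares of the blocks, using \eqref{eq:Gammabound} and \eqref{eq:ZH}. We obtain
$$
|\sE|^2+|\sE w|^2+|\sE'|^2\le\frac C\eps\Lambda^{2\kappa+3}|z|^2.
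$$
Since $\sH$ is symmetric, $\tr(\sH w\sH)=\Lambda^\kappa|\sH|_\lambda^2\ge|\sH|^2$. Young's inequality then gives
$$
\tr(\nabla V\circ\nabla W)=\tr\bigl((\sH+\sE)(w\sH+\sE')\bigr)\ge\frac12\Lambda^\kappa|\sH|_\lambda^2-\frac C\eps\Lambda^{2\kappa+3}|z|^2.
$$
Inserting these estimates in \eqref{eq:Bochner} and using Step 1, we get $\eps\int\Lambda^\kappa|\sH|_\lambda^2\le C$.

\smallskip\noindent
{\bf Step 3.} {\it The $L^4$ bound.} An integration by parts gives
$$
\int|z|^4=-\int\psi\,\bigl(|z|^2Q\psi+2\la\sZ z,z\ra\bigr)\le C\int|z|^2(1+|\sZ|).
$$
Hence $\int|z|^4\le C\int(1+|\sZ|^2)$. By \eqref{eq:ZH}, $|\sZ|^2\le2|\sH|^2+C\Lambda|z|^2/\eps$, and Steps 1 and 2 conclude.
\end{proof}

\subsection{Comparison of the two operators}

We first express $L$ in terms of $z$ and $\sH$. Put $K_j(t)=t\wedge t_j$ and define $\Theta_j:T_{x_j}M\to\HH$ by
$$
\sqrt\eps\,\Theta_j=K_jU_j^{-1}-K_{j-1}U_{j-1}^{-1}T_j^*=(K_j-K_{j-1})U_j^{-1}+K_{j-1}U_{j-1}^{-1}r_j^*.
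$$
We have $\sqrt\eps\,\nabla_j\psi=z_j-T_{j+1}^*z_{j+1}$, where the last term is absent for $j=n$. So \eqref{eq:grad} becomes $D(\psi\circ\pi)=\sum_j\Theta_jz_j$, and
\begin{equation}\label{eq:Gram}
\la D(\varphi\circ\pi),D(\psi\circ\pi)\ra=\la Gz_\psi,z_\varphi\ra,\qquad G_{jk}:=\Theta_j^*\Theta_k.
\end{equation}
Since $\Theta_kv$ is constant on $[t_k,1]$, one finds
\begin{equation}\label{eq:G}
G_{jj}=\Id+\frac{t_{j-1}}\eps r_jr_j^*,\qquad G_{jk}=\eps^{-1/2}r_jY_{jk}\quad\text{for }k<j,
\end{equation}
where
$$
Y_{jk}=U_{j-1}\bigl(\sqrt\eps\,U_k^{-1}+\eps^{-1/2}t_{k-1}U_{k-1}^{-1}r_k^*\bigr)=O(\sqrt\eps\lambda_k^2)
$$
depends only on $\gamma|_{[0,t_{j-1}]}$.

Next we apply \eqref{eq:div} to \eqref{eq:grad}, with $F=\la\nabla_i\psi,U_ie_\alpha\ra$ and $h=K_ie_\alpha$. The coefficient of $\nabla^2\psi$ is the block matrix $((t_i\wedge t_k)U_iU_k^{-1})=AGA^*$. The coefficient of $\nabla_i\psi$ is $-\ell_i$, where
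$$
\ell_i=U_i\Bigl(b_{t_i}+\frac12\int_0^1(t\wedge t_i)\Ric\,db-\int_0^{t_i}t\,\Ric\circ db\Bigr).
$$
Thus
\begin{equation}\label{eq:L}
L(\psi\circ\pi)=\tr(G\sH)-\la\beta,z\ra,\qquad\beta_j:=\eps^{-1/2}(\ell_j-T_j\ell_{j-1}).
\end{equation}

Finally, let $\bar G=\E_xG$. By \eqref{eq:good} and \eqref{eq:G}, on $\mathcal O$ this matrix is block diagonal, with $\bar G_{jj}=\Id+\eps^{-1}t_{j-1}(\Id-T_jT_j^*)$. By \eqref{eq:r}, \eqref{eq:exp} and $\tau^0\tau^{0*}=\Id$,
\begin{equation}\label{eq:Gbar}
|\bar G_{jj}-\Id|\le C\eps\lambda_j^4,\qquad|\nabla\bar G_{jj}|\le C\qquad\text{on }\mathcal O.
\end{equation}
Outside $\mathcal O$ we only use that all blocks of $G$ are bounded by $C/\eps$. In view of \eqref{eq:bad} and $\lambda_j^4\le\sqrt{\Lambda/\eps}$, we get on the whole of $M^n$
\begin{equation}\label{eq:Gop}
|(\bar G-\Id)y|\le C\sqrt\eps\,\Lambda|y|.
\end{equation}

\begin{proposition}\label{prop:comp}
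There is an absolute constant $\kappa$ such that, for all $\psi\in C^\infty(M^n)$,
$$
\|L(\psi\circ\pi)-(Q\psi)\circ\pi\|_2^2\le C\int\Lambda^\kappa\bigl(|z|^2+\eps|\sH|_\lambda^2\bigr)\,d\mm_n+C\Bigl(\eps\int|z|^4\,d\mm_n\Bigr)^{1/2}.
$$
\end{proposition}
\begin{proof}
We write $L\psi$ for $L(\psi\circ\pi)$. We call a quantity \emph{controlled} if its $L^2(\mm_x)$ norm is at most $C\Lambda^{\kappa}(|z|+\sqrt\eps|\sH|_\lambda)$ for some absolute constant $\kappa$.

\smallskip\noindent
{\bf Step 1.} {\it Outside $\mathcal O$, both $L\psi$ and $Q\psi$ are controlled.} Splitting $\ell_i$ over the intervals $J_j$, Lemma~\ref{lem:bridge} gives $\ell_i=O(\sqrt\eps\sum_j\lambda_j)=O(1/\eps)$. So \eqref{eq:L} yields $\|L\psi\|_{2,x}\le C\eps^{-2}(|\sH|+|z|)$. Also $Q\psi=\tr(\sZ+\Gamma_{Az})+d\log\rho(Az)$, and \eqref{eq:Gammabound}, \eqref{eq:ZH} and Lemma~\ref{lem:kernel} give $|Q\psi|\le C\eps^{-1}\Lambda^2(|\sH|+|z|)$. We conclude by \eqref{eq:bad}. In the remaining steps $x\in\mathcal O$.

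\smallskip\noindent
{\bf Step 2.} {\it The difference $\E_xL\psi-Q\psi$ is controlled.} Testing against functions supported in $\mathcal O$ and using \eqref{eq:Gram}, we find $\E_xL\psi=\Div_\rho(A\bar Gz)$ a.e.\ in $\mathcal O$. Let $y=(\bar G-\Id)z$ and $W=Ay$. By \eqref{eq:Gamma},
$$
\E_xL\psi-Q\psi=\tr\bigl((\bar G-\Id)\sZ\bigr)+\tr\bigl(v\mapsto(\nabla_{Av}\bar G)z\bigr)+\tr\Gamma_W+d\log\rho(W).
$$
We use \eqref{eq:Gbar}. The first term is at most $C\eps\sum_j\lambda_j^4|\sZ_{jj}|$. It is controlled, by \eqref{eq:ZH} and
\begin{equation}\label{eq:diag}
\eps\sum_j\lambda_j^4|\sH_{jj}|\le\sqrt{\eps\Lambda}\,|\sH|_\lambda.
\end{equation}
The second term is at most $C\sqrt\eps\sum_j|z_j|\le C|z|$. For the last two, we have $|y_j|\le C\eps\lambda_j^4|z_j|$ and $|W|_\infty\le C\eps\sqrt\Lambda|z|$. So by \eqref{eq:Gammabound} and Lemma~\ref{lem:kernel} they are at most
$$C\sum_j\lambda_j^2(|y_j|+|W|_\infty)\le C\Lambda^{3/2}|z|.$$
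It remains to estimate the conditional variances of the two terms in \eqref{eq:L}.

\smallskip\noindent
{\bf Step 3.} {\it The quantity $\tr(G\sH)-\tr\sH$ is controlled.} By \eqref{eq:G} it equals
$$
\frac1\eps\sum_jt_{j-1}\tr(r_jr_j^*\sH_{jj})+\frac2{\sqrt\eps}\sum_j\tr\Bigl(r_j\sum_{k<j}Y_{jk}\sH_{kj}\Bigr).
$$
The first sum is controlled by \eqref{eq:r} and \eqref{eq:diag}. The terms of the second sum are orthogonal in $L^2(\mm_x)$, since $r_j$ is centered and independent of the previous bridges. Its second moment is therefore at most
$$
\frac C\eps\sum_j\eps^2\lambda_j^4\Bigl(\sum_{k<j}\E_x|Y_{jk}|^2\Bigr)\sum_k|\sH_{kj}|^2\le C\eps\Lambda|\sH|_\lambda^2.
$$

\smallskip\noindent
{\bf Step 4.} {\it The first order term.} Let $\sigma_j=U_j\int_{t_j}^1\Ric\,db$. From $\ell_j-T_j\ell_{j-1}=(\ell_j-\tau_j\ell_{j-1})+r_j\ell_{j-1}$ we get
\begin{equation}\label{eq:beta}
\la\beta,z\ra=\frac1{\sqrt\eps}\sum_j\la\zeta_j,z_j\ra+\frac{\sqrt\eps}2\sum_j\la\sigma_j,z_j\ra+\frac1{\sqrt\eps}\sum_j\la r_j\ell_{j-1},z_j\ra,
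\end{equation}
where
$$
\zeta_j=U_j\Bigl(b_{t_j}-b_{t_{j-1}}+\frac12\int_{J_j}(t-t_{j-1})\Ric\,db-\int_{J_j}t\,\Ric\circ db\Bigr).
$$
By Lemma~\ref{lem:bridge},
$$\zeta_j=(\Id-t_{j-1}\Ric_{x_{j-1}})\Pi_{x_{j-1}}(x_j-x_{j-1})+O(\eps\lambda_j^2).$$
So the first sum in \eqref{eq:beta} has conditional standard deviation at most $C\sqrt\eps\sum_j\lambda_j^2|z_j|\le C\sqrt\Lambda|z|$.

For the second sum, notice that $\sigma_n=0$ and $\sigma_{j-1}=s_j+\tau_j^*\sigma_j$, where $s_j=U_{j-1}\int_{J_j}\Ric\,db$ is $j$-local and $O(\sqrt\eps\lambda_j)$. In particular $\sigma_j$ is independent of the first $j$ bridges, and $|\E_x\sigma_j|\le C\Lambda/\sqrt\eps$. In the identity
$$
\sigma_{j-1}-\E_x\sigma_{j-1}=\bigl(s_j-\E_xs_j+r_j^*\E_x\sigma_j\bigr)+\tau_j^*(\sigma_j-\E_x\sigma_j)
$$
the two summands are orthogonal, and $\tau_j$ is an isometry. Hence $\Var_x\sigma_{j-1}\le\Var_x\sigma_j+C\eps\lambda_j^4\Lambda^2$, and so $\Var_x\sigma_j\le C\Lambda^3$. The second sum thus has conditional standard deviation at most $C\Lambda^{3/2}|z|$.

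We estimate the third sum $Y$ in \eqref{eq:beta} directly in $L^2(\mm)$. Write $\ell_i=U_i(c_i+t_iI/2)$, where
$$
I=\int_0^1\Ric\,db,\qquad c_i=b_{t_i}+\frac12\int_0^{t_i}(t-t_i)\Ric\,db-\int_0^{t_i}t\,\Ric\circ db.
$$
Under $\mm$ the process $b$ is a Brownian motion, so $\|I\|_q+\|c_i\|_q\le C$ for all $q<\infty$. Also $\|r_j\|_q\le C\eps$, by \eqref{eq:r} and Lemma~\ref{lem:weights}. We have $\sqrt\eps\,Y=S+\frac12\la S',I\ra$, with
$$
S=\sum_j\la r_jU_{j-1}c_{j-1},z_j\ra,\qquad S'=\sum_jt_{j-1}U_{j-1}^{-1}r_j^*z_j .
$$
For $x\in\mathcal O$ both are sums of martingale differences under $\mm_x$. We apply Burkholder's inequality in $L^3(\mm_x)$, integrate in $x$ and use H\"older's inequality. This gives
$$
\bigl\|1_{\{\pi\in\mathcal O\}}(|S|+|S'|)\bigr\|_3\le C\|z\circ\pi\|_4\,\Bigl\|\max_j|r_j|(1+|c_{j-1}|)\Bigr\|_{12}\le C\eps^{11/12}\|z\circ\pi\|_4.
$$
Since $\|I\|_6\le C$, we conclude that $\|1_{\{\pi\in\mathcal O\}}Y\|_2\le C\eps^{5/12}\|z\circ\pi\|_4\le C\eps^{1/4}\|z\circ\pi\|_4$. This accounts for the last term in the statement.
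\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:esa}]
Since $L$ is symmetric and nonpositive, we have to show that $(\Id-L)\Cyl$ is dense in $L^2(X,\mm)$. Dyadic functions are dense, so it suffices to approximate a dyadic $\varphi$ weakly.

For large $n$ let $\psi_n\in C^\infty(M^n)$ solve $\psi_n-Q\psi_n=\varphi$. Then $\psi_n\circ\pi\in\Cyl$ and
$$
e_n:=\varphi-(\Id-L)(\psi_n\circ\pi)=L(\psi_n\circ\pi)-(Q\psi_n)\circ\pi .
$$
By Propositions~\ref{prop:res} and \ref{prop:comp}, the sequence $(e_n)$ is bounded in $L^2(X,\mm)$. If $g$ is dyadic and $n$ is large, \eqref{eq:Gram}, \eqref{eq:Gop} and Proposition~\ref{prop:res} give
$$
|\E[g\,e_n]|=\Bigl|\int\la(\bar G-\Id)z_{\psi_n},z_g\ra\,d\mm_n\Bigr|\le C\sqrt\eps\int\Lambda|z_{\psi_n}|\,d\mm_n\le C\sqrt\eps .
$$
Hence $e_n\to0$ weakly. So $\varphi$ belongs to the weak closure of the vector space $(\Id-L)\Cyl$, which coincides with its norm closure.
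\end{proof}

\section{Appendix: proof of Lemma~\ref{lem:bridge}}

{\bf Step 1.} {\it The drift.} The bridge is a semimartingale on $[0,\eps]$, and $db=dw+a_t\,dt$ with $a_t=U_t^{-1}\nabla\log p_{\eps-t}(\cdot,y)(\gamma_t)$, see \cite[Sections~5.4 and 5.5]{Hsu}. For $0<s\le\eps/2$, \eqref{eq:gauss} bounds the density of $\gamma_{\eps-s}$ as follows:
$$
\frac{p_{\eps-s}(x,z)p_s(z,y)}{p_\eps(x,y)}\le e^{C\lambda^2}p_s(z,y).
$$
So the probability that $|\gamma_{\eps-s}-y|>r\sqrt s$ is at most $\min\{1,e^{C\lambda^2-r^2/C}\}$, and therefore $\gamma_{\eps-s}-y=O(\sqrt s\lambda)$. In the same way $\gamma_s-x=O(\sqrt s\lambda)$. Since $|x-y|\le\sqrt\eps\lambda$, it follows that $\gamma_t-y=O(\lambda\sqrt{\eps-t})$ for all $t<\eps$. Now \eqref{eq:logder} gives (i).

\smallskip\noindent
{\bf Step 2.} {\it Stochastic integrals.} Let $\Psi$ be a continuous adapted process, $q\ge2$ and $s\le\eps$. By (i) and the Burkholder--Davis--Gundy and H\"older inequalities,
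\begin{equation}\label{eq:BDG}
\Bigl\|\int_0^s\Psi\,db\Bigr\|_{L^q}\le C\sqrt\eps\,\lambda\sup_t\|\Psi_t\|_{L^{2q}}.
\end{equation}
The frame $U$ solves a Stratonovich equation driven by $b$, with smooth coefficients on a compact manifold. Hence the It\^o and Stratonovich integrals of $\eta\,\Phi(U)$ differ by at most $C\eps$, and the first claim in (ii) follows. By the chain rule we also get $\Phi(U_t)-\Phi(U_0)=O(\sqrt\eps\lambda)$. Applying \eqref{eq:BDG} to $\Psi=\Phi(U)-\Phi(U_0)$ completes the proof of (ii).

\smallskip\noindent
{\bf Step 3.} {\it Parallel transport.} The first two claims in (iii) follow from (ii) and \eqref{eq:dev}. For the same reason,
$$
(U_\eps-U_0)e_\alpha={\rm II}(U_0b_\eps,U_0e_\alpha)+O(\eps\lambda^2).
$$
The main term is normal to $T_xM$, so $\Pi_xU_\eps-U_0=O(\eps\lambda^2)$. This means that $\Pi_x|_{T_yM}-\tau^{-1}=O(\eps\lambda^2)$, and taking adjoints we obtain the last claim. \qed

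\end{document}
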